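\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\ta}{\mathtt{a}}
\newcommand{\tb}{\mathtt{b}}
\newcommand{\tc}{\mathtt{c}}
\newcommand{\tp}{\mathsf{p}}
\newcommand{\tv}{\mathsf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\del}{\twoheadrightarrow}
\newcommand{\cd}[1]{\langle #1\rangle}
\newcommand{\lend}{{\vdash}}
\newcommand{\rend}{{\dashv}}
\newcommand{\bl}{{\sqcup}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}

\begin{document}
\title{Base change and undecidable rewriting systems with two rules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Matiyasevich and S\'enizergues proved that the accessibility problem, the common descendant problem and the termination problem can be undecidable for a semi-Thue system with three rules. We show that two rules suffice for each of these problems. For accessibility this is optimal. Our systems imitate Goodstein-like processes in which the remainder of a number selects the next base, and their first rule always deletes the same word of length $20$. We also obtain a true termination statement about a system with two rules which is unprovable in $\mathrm{ID}_1$.
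\end{abstract}

\section{Introduction}

This article belongs to the search for the smallest rewriting systems with undecidable behaviour. A semi-Thue system is a finite set of rules $X\to Y$ between words, and a rewriting step replaces one factor $X$ by $Y$. For a fixed system, the \emph{accessibility problem} asks whether a given word can be rewritten into another given word. The \emph{common descendant problem} asks whether two given words can be rewritten into the same word. The \emph{termination problem} asks whether all derivations from a given word are finite.

Undecidability in this area goes back to Post \cite{Post} and Markov. Matiyasevich \cite{Mat} found a semigroup with three defining relations and undecidable word problem, and in 1996 Matiyasevich and S\'enizergues \cite{MS} showed that each of the three problems above is undecidable for a system with three directed rules. For one rule accessibility is decidable, because the length of words is monotone along derivations. The case of two rules (see \cite{MS,Nicolas}) has, as far as we know, remained open for all three problems. We settle it here.

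Our processes resemble those in the treatment of Goodstein sequences \cite{Goodstein} by Weiermann \cite{W}. There a number is written uniquely as $A_a(k,b)+l$, where $A$ is an Ackermann function with base $k$, and the process changes the base in this normal form. The process is analyzed by an assignment which base change leaves unaltered. We use division with remainder, which corresponds to the level $A_1$, and let the remainder $l$ select the new base. By a theorem of Conway \cite{Conway} such processes are universal. What makes them economical is that a single identity performs the change between \emph{any} two bases. This identity becomes the first rule, and the table of bases goes into the second rule. We control derivations by an assignment which takes its values in a set on which a group acts.

In the first part we treat accessibility and common descendants. The main difficulty is that the second rule inserts the whole table whenever it is applied. We arrange that the first rule can erase all entries except a chosen one. The assignment then shows that the second rule is never applicable at an unintended position.

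In the second part we treat termination. Here a wrong choice must not lead to an infinite derivation. We therefore split the left side of the second rule into two halves which have to be supplied by different earlier steps. As a consequence the giant Goodstein principle of \cite{W} turns into a termination statement for two rules.

Several ingredients come from group theory. The group behind the first rule, its positive relator and the undecidability of its submonoid membership problem are due to Foniqi, Gray and Nyberg-Brodda \cite{FGN}, who build on Lohrey and Steinberg \cite{LS}. Lemma \ref{bc} gives a direct version of this undecidability in terms of base change. A related use of arithmetic progressions occurs in \cite{Kaz}. Conjugation by free letters, in order to keep track of a submonoid, is taken from Gray's work on one-relator inverse monoids \cite{Gray}. Lemma \ref{inv} is a directed form of Adian's overlap argument \cite{Adian}, and the cooperation of two halves in the second part is modelled on tile self-assembly \cite{Winfree}.

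\section{Base change and the accessibility problem for two rules}

In \cite{W} one has $A_1(k,b)=k\cdot(1+b)$ and, by convention, $A_1(k,-1)=0$. So at this level the normal form of $m$ is $m=A_1(k,b-1)+l=k\cdot b+l$ with $l<k$.

\begin{defi}
A \emph{table} consists of a base $k\geq 2$ and natural numbers $k_l,e_l$ for $l<k$. If $m=k\cdot b+l$ with $l<k$, then the \emph{base change} of $m$ is $m':=k_l\cdot b+e_l$. We say that $m$ \emph{stops} if $1$ occurs in the sequence $m,m',m'',\ldots$.
\end{defi}

\begin{lem}[Conway]\label{conway}
For every recursively enumerable set $E$ there are a table and a number $c$ such that $i\in E$ iff $c\cdot 2^i$ stops.
\end{lem}
Proof. Take a register machine \cite{Minsky} which, with $i$ in its first register, halts iff $i\in E$, and which empties all registers before halting. Assign distinct primes to the registers and the instructions, with $2$ for the first register, and let $k$ be their product. Code a configuration by the prime of the current instruction times the product of the register primes raised to the register contents.

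One step multiplies the code $m$ by a fraction $r_l$ which depends only on the remainder $l$ of $m$ modulo $k$, and whose denominator divides $k$ and $l$. The halting instruction divides by its own prime. For remainders which belong to no configuration put $r_l:=1$. Now let $k_l:=r_lk$ and $e_l:=r_ll$, and let $c$ be the prime of the first instruction.\hfill$\Box$

\medskip
{\bf Convention.} From now on a table is fixed.

\medskip
We next express base change in the group
$$G:=\langle x,y\mid \rho\rangle,\qquad\mbox{where }\rho:=x^2y^2x^2y^{-2}.$$
Put $u:=x^2$, $t:=y^2$ and $w:=y^4$. The group $G$ arises from the Klein bottle group $K=\langle u,t\mid tut^{-1}=u^{-1}\rangle$ by amalgamating $\langle x\rangle$ along $\langle u\rangle$ and $\langle y\rangle$ along $\langle t\rangle$. Every element of $K$ is uniquely of the form $u^it^j$. Hence $u,w$ form a basis of a free abelian group which meets $\langle t\rangle$ in $\langle w\rangle$. Moreover $x$ commutes with $u$ and $y$ commutes with $w$.

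The normal form theorem for amalgams \cite{Serre} gives the following.
\begin{itemize}
\item[$(*)$] Assume $h_0z_1h_1\cdots z_rh_r=1$, where $r>0$, $h_i\in K$ and $z_i\in\{x^{\pm1},y^{\pm1}\}$. Then for some $0<i<r$ either $z_i,z_{i+1}\in\{x^{\pm1}\}$ and $h_i\in\langle u\rangle$, or $z_i,z_{i+1}\in\{y^{\pm1}\}$ and $h_i\in\langle t\rangle$.
\end{itemize}

For $l<k$ and $i,j\geq0$ put
$$\beta(l,i,j):=u^{-l}\,(u^{-k}w)^i\;y\;(w^{-1}u^{k_l})^j\,u^{e_l}\;x .$$
Let $C\subseteq G$ consist of all products $\beta_1\cdots\beta_r\,u^{-1}(x^{-1}y^{-1})^s$, where $r,s\geq 0$ and every factor $\beta_1,\ldots,\beta_r$ is of the form $\beta(l,i,j)$.

\begin{lem}\label{bc}
\begin{enumerate}
\item If $m=k\cdot b+l$ with $l<k$, then $u^m\beta(l,b,b)=yx\,u^{m'}$.
\item The number $m$ stops iff $u^{-m}\in C$.
\end{enumerate}
\end{lem}
Proof. The left side of the first assertion equals $w^byw^{-b}u^{m'}x=yx\,u^{m'}$. If $m$ reaches $1$ after $r$ base changes, then $r$ applications of this identity give $u^m\beta_1\cdots\beta_r=(yx)^ru$, and so $u^{-m}\in C$.

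For the converse assume that
\begin{equation}\label{eq}
(x^{-1}y^{-1})^s\,u^m\,\beta_1\cdots\beta_r\,u^{-1}=1 .
\end{equation}
We show by induction on $r$ that $m$ stops.

Case 1. $r=0$. Then $(*)$ yields $s=0$, and hence $m=1$.

Case 2. $r>0$. Let $\beta_1=\beta(l,i,j)$. The displayed letters $x^{\pm1}$ and $y^{\pm1}$ alternate, except where the last $y^{-1}$ meets the $y$ of $\beta_1$. So $(*)$ yields $s>0$ and $u^{m-l-ki}w^i\in\langle t\rangle$. Thus $m=k\cdot i+l$ is the normal form of $m$, and the two letters cancel. Now the alternation fails only at
$$x^{-1}\cdot w^{i-j}u^{k_lj+e_l}\cdot x,$$
and $(*)$ yields $j=i$. By the first assertion, (\ref{eq}) becomes an equation of the same form for $m'$, $r-1$ and $s-1$. So $m'$ stops, and therefore $m$ stops.\hfill$\Box$

\medskip
Our systems work over the alphabet $\{\ta,\tb,\tc\}$. Their first rule is $L\to\eps$, where $\eps$ is the empty word and
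$$L:=\mathtt{aba\;cc\;aba\;cccc\;aba\;cc\;aba}.$$
This is the word to which $\rho$ freely reduces under the substitution $x\mapsto\mathtt{abacc}$, $y\mapsto\tc$. We write $U\del U'$ if $U'$ is obtained from $U$ by finitely many applications of the first rule.

\begin{lem}\label{inv}
For each $z\in\{\ta,\tb,\tc\}$ there are words $[z]$ and $[z^{-1}]$ over $\{\ta,\tb,\tc\}$ such that
$$[z]\del z,\qquad [z][z^{-1}]\del\eps,\qquad [z^{-1}][z]\del\eps .$$
\end{lem}
Proof. Call $U$ invertible if there is a word $\overline U$ with $U\overline U\del\eps$ and $\overline UU\del\eps$. Products of invertible words are invertible. If $UV\del\eps$ and $V'U\del\eps$, then $U$ is invertible with $\overline U:=V'UV$.

We treat $z=\ta,\tb,\tc$ in this order and let $f$ be $\eps,\ta,\mathtt{aba}$ respectively. Then $L=fzV=V'zf$ for some words $V,V'$. By the previous steps there is an invertible word $F$ with $F\del f$. Put $[z]:=\overline FF\,z\,F\overline F$. Then $[z]\del z$, and
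$$[z]\,VF\del\overline FLF\del\eps,\qquad FV'\,[z]\del FL\overline F\del\eps .$$
So $[z]$ is invertible.\hfill$\Box$

\medskip
We fix these six words and extend $[\cdot]$ by concatenation to words over $\ta^{\pm1},\tb^{\pm1},\tc^{\pm1}$. Give $\ta,\tb,\tc$ the \emph{weights} $1,-2,0$, and let the weight of a word be the sum of the weights of its letters. Then $L$ has weight $0$. Let $\kappa\geq2$ bound the absolute values of the weights of all prefixes of the six words.

\begin{defi}
Let $n\geq1$. Put $\theta:=n+2\kappa$ and $N:=\theta+1$. Let $\Gamma$ be the free product of $G$ and the free group on $s_1,\ldots,s_n$.
\begin{enumerate}
\item A \emph{marked word} is a word over $x^{\pm1},y^{\pm1},s_1^{\pm1},\ldots,s_n^{\pm1}$ and two \emph{tokens} $\tp,\tv$. Its \emph{value} in $\Gamma$ is computed by ignoring the tokens. It is \emph{null} if its value is $1$. The \emph{position} of an occurrence of a token is the value of the prefix before it.
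\item The \emph{code} $\cd X$ of a marked word $X$ is obtained by the substitution
\begin{gather*}
x\mapsto\mathtt{abacc},\qquad y\mapsto\tc,\qquad s_i\mapsto\ta^i\tc\ta^{-i},\\
\tp\mapsto\ta^N\tb^2\tb^{-2}\ta^{-N},\qquad\tv\mapsto\ta^{-N}\ta^N,
\end{gather*}
with inverse letters going to the formally inverse words, followed by $[\cdot]$.
\item Let $\cW$ be a finite set of null marked words. A \emph{move} deletes a token, or deletes two adjacent mutually inverse letters, or deletes a factor $\rho$, or replaces a factor $\tp\tv$ by a member of $\cW$. We write $X\Rightarrow Y$ if finitely many moves lead from $X$ to $Y$.
\end{enumerate}
\end{defi}

If $Y$ is obtained from $X$ by deleting moves, then Lemma \ref{inv} gives $\cd X\del\cd Y$. The moves of the last kind are all imitated by one further rule, as we show next.

\begin{lem}\label{opt}
For every null marked word $W$ there is a null marked word $O(W)$ such that
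\begin{enumerate}
\item deleting moves lead from $O(W)$ to $\eps$,
\item deleting moves lead from $O(W)$ to $W$,
\item $O(W)$ and $W$ have the same tokens at the same positions.
\end{enumerate}
\end{lem}
Proof. Let $W_0$ be $W$ without its tokens. Then $W_0$ is freely equal to a product $\prod_i g_i\rho^{\eta_i}g_i^{-1}$ with $\eta_i=\pm1$. Put $\rho_i:=\rho$ if $\eta_i=1$ and $\rho_i:=\rho\rho^{-1}$ otherwise, and let
$$O(W):=W\,W_0^{-1}\prod_ig_i\rho_ig_i^{-1}.$$
For the first assertion we delete the tokens, erase each $\rho_i$, and cancel what remains. For the second assertion we delete $\rho$ from each $\rho_i$ with $\eta_i=-1$. The part to the right of $W$ is then freely trivial and can be cancelled. The third assertion is clear.\hfill$\Box$

\begin{defi}
The system $\cR(\cW)$ consists of the two rules
$$L\to\eps\qquad\mbox{and}\qquad S\to M,$$
where $S:=\cd{\tp\tv}$ and $M:=\cd{\prod_{W\in\cW}O(W)}$, the product being taken in some fixed order. We write $\to^*$ for derivability in $\cR(\cW)$.
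\end{defi}

\begin{lem}\label{sim}
\begin{enumerate}
\item $S\del\eps$ and $M\del\eps$.
\item $X\Rightarrow Y$ implies $\cd X\to^*\cd Y$. Each replacement of $\tp\tv$ costs one application of the second rule.
\end{enumerate}
\end{lem}
Proof. By Lemma \ref{opt} we have $M\del\eps$ and $M\del\cd W$ for every $W\in\cW$. Both assertions follow.\hfill$\Box$

\medskip
We now define the assignment which controls arbitrary derivations. For $i\in\mathbb Z$ define a homomorphism $\varphi_i:G\to\Gamma$ as follows. The map $\varphi_0$ is the inclusion. For $1\leq i\leq n$ put $\varphi_i(x):=1$ and $\varphi_i(y):=s_i$. All other $\varphi_i$ are trivial.

\begin{defi}
A \emph{point} is a pair $(\ga,i)\in\Gamma\times\mathbb Z$, and $i$ is its \emph{level}. The letters act on the points from the right by the permutations
\begin{align*}
(\ga,i)\cdot\ta&:=(\ga,\,i+1),\\
(\ga,i)\cdot\tb&:=(\ga\,\varphi_{i-1}(xy^{-2}),\,i-2),\\
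(\ga,i)\cdot\tc&:=(\ga\,\varphi_i(y),\,i).
\end{align*}
The \emph{trace} of a word $U$ from a point is the list of the images of this point under the prefixes of $U$. If no point is mentioned, the trace starts at $(1,0)$. A point $(\ga,i)$ is a \emph{peak at $\ga$} if $i>\theta$, and a \emph{valley at $\ga$} if $i<-\theta$.
\end{defi}

The word $\mathtt{aba}$ sends $(\ga,i)$ to $(\ga\varphi_i(xy^{-2}),i)$. Therefore $L$ sends $(\ga,i)$ to $(\ga\varphi_i(\rho),i)=(\ga,i)$. It follows that $S$ and $M$ also act trivially, that $[z]$ acts like $z$, and that $[z^{-1}]$ acts like its inverse. In particular both rules preserve the action of a word. If $X$ is a marked word with value $\de$, then $(\ga,0)\cdot\cd X=(\ga\de,0)$.

Let $\lambda^+$ be the largest weight of a prefix of $\cd\tp$, and let $\lambda^-$ be the least weight of a prefix of $\cd\tv$. Then $\lambda^+\geq N$ and $\lambda^-\leq-N$.

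\begin{lem}\label{trace}
Let $X$ be a marked word, and consider the trace of $\cd X$ from $(\ga,0)$.
\begin{enumerate}
\item All its levels lie in $[\lambda^-,\lambda^+]$.
\item It has a peak at $\de$ iff $X$ has a token $\tp$ at position $\ga^{-1}\de$.
\item It has a valley at $\de$ iff $X$ has a token $\tv$ at position $\ga^{-1}\de$.
\end{enumerate}
\end{lem}
Proof. It suffices to treat single letters $X$. If $X$ is not a token, then the levels lie in $[-1-\kappa,n+\kappa]\subseteq[-\theta,\theta]$.

Let $X=\tp$. The word $\cd\tp$ is a concatenation of blocks $[z^{\pm1}]$. Since $N-4>n$, the points between the blocks have the form $(\ga,j)$ with $0\leq j\leq N$, and one of them is $(\ga,N)$. So there is a peak at $\ga$ and there is no valley. A block which reaches a level above $\theta=n+2\kappa$ starts above $n+\kappa$, and hence stays above $n$. At these levels no letter changes the first coordinate. So all peaks are at $\ga$.

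For $X=\tv$ the points between the blocks are $(\ga,j)$ with $-N\leq j\leq0$. A block which reaches a level below $-\theta$ stays below $0$, and we conclude in the same way.\hfill$\Box$

\medskip
Call a word \emph{tame} if all levels of its trace lie in $[\lambda^-,\lambda^+]$.

\begin{lem}\label{step}
Let $U$ be tame, and let $U'$ be obtained from $U$ by one step of $\cR(\cW)$. Then $U'$ is tame, and the following holds.
\begin{enumerate}
\item If the first rule is used, then the trace of $U'$ is a sublist of the trace of $U$.
\item If the second rule is used, then the replaced occurrence of $S$ starts at a point $(\ga,0)$. We say that the rule \emph{fires at $\ga$}. The step removes at least one peak at $\ga$ and one valley at $\ga$ from the trace. It adds peaks (valleys) only at elements $\ga\alpha$, where $\alpha$ is a position of $\tp$ (of $\tv$) in a member of $\cW$.
\end{enumerate}
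\end{lem}
Proof. The first assertion holds since $L$ acts trivially. The word $S$ has prefixes of weight $\lambda^+$ and of weight $\lambda^-$. So in a tame word it can only start at level $0$. Since $S$ and $M$ act trivially, the step replaces the trace of $S$ from $(\ga,0)$ by the trace of $M$ from $(\ga,0)$ and changes nothing else. Now Lemmata \ref{opt} and \ref{trace} apply.\hfill$\Box$

\medskip
It remains to choose $\cW$. The set $C$ is given by a regular expression. So there is a finite automaton with states $1,\ldots,n$, whose transitions $(q,g,q')$ carry words $g$ over $x^{\pm1},y^{\pm1}$, such that $C$ is the set of values of the paths from $1$ to $2$. Let $\mathcal H$ consist of the words
$$x^{\pm1},\qquad y^{\pm1},\qquad s_1,\qquad s_q\,g\,s_{q'}^{-1}\quad\mbox{for the transitions }(q,g,q').$$
Let $H$ be the submonoid of $\Gamma$ generated by $\mathcal H$.

\begin{lem}\label{mon}
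If $h\in G$ and $s_1hs_2^{-1}\in H$, then $h\in C$.
\end{lem}
Proof. Every element of $H$ is a product of elements of $G$, letters $s_q$, and blocks $s_qgs_{q'}^{-1}$, where $g$ is the value of a path from $q$ to $q'$. Write $s_1hs_2^{-1}$ in this way with as few letters $s_q^{\pm1}$ as possible. Then no block equals $1$.

Moreover, the final letter $s_{q'}^{-1}$ of a block is never followed, after factors from $G$ with product $1$, by $s_{q'}$. Otherwise we could merge two blocks into one, or replace $s_qgs_{q'}^{-1}\cdot s_{q'}$ by $s_q\cdot g$. So no letters $s_q^{\pm1}$ cancel. By the normal form theorem for free products our product contains exactly one block, and this block is $s_1hs_2^{-1}$.\hfill$\Box$

\medskip
For $m\geq0$ put
$$\ga_m:=s_1u^{-m}s_2^{-1}\qquad\mbox{and}\qquad T_m:=\cd{\ga_m}\,[\ta^N]\;\tb\tb\;[\tb^{-2}\ta^{-N}]\,\cd{\ga_m^{-1}}.$$

\begin{theo}\label{acc}
Let $\cW:=\{\tp\tv\tp\tv,\ \rho,\ \rho^{-1}\}\cup\{g\,\tp\tv\,g^{-1}:g\in\mathcal H\}$. Then for the system $\cR(\cW)$ the following are equivalent.
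\begin{enumerate}
\item The number $m$ stops.
\item $S\to^*T_m$.
\item $S$ and $T_m$ have a common descendant.
\end{enumerate}
\end{theo}
Proof. Assume the first assertion, and write $o$ for $\tp\tv$. We have $o\Rightarrow o^j$ for all $j\geq0$, and $o\Rightarrow g\,o\,g^{-1}$ for every concatenation $g$ of words from $\mathcal H$.

We claim that $o\Rightarrow X$ for every word $X$ over $x^{\pm1},y^{\pm1}$ with value $1$. Indeed, $X$ is freely equal to a product $\prod_ig_i\rho^{\eta_i}g_i^{-1}$ over the same letters, and so
$$o\ \Rightarrow\ X\,o\,X^{-1}\prod_ig_i\,o\,g_i^{-1}\ \Rightarrow\ X\,X^{-1}\prod_ig_i\rho^{\eta_i}g_i^{-1}\ \Rightarrow\ X .$$

By Lemma \ref{bc} some path from $1$ to $2$ carries a word $f$ with value $u^{-m}$. The concatenation of the corresponding words from $\mathcal H$ cancels to $s_1fs_2^{-1}$. Using the claim twice we obtain
\begin{align*}
o&\Rightarrow (s_1\,o\,s_1^{-1})\,(s_1fs_2^{-1}\,o\,s_2f^{-1}s_1^{-1})\,(s_1\,o\,s_1^{-1})\\
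&\Rightarrow s_1\,(u^{-m}f^{-1})\,fs_2^{-1}\,o\,s_2f^{-1}\,(fu^m)\,s_1^{-1}\\
&\Rightarrow\ga_m\,\tp\,\ga_m^{-1}.
\end{align*}
Lemma \ref{sim} and $[\tb]\del\tb$ now give the second assertion, which clearly implies the third.

Finally let $U$ be a common descendant of $S$ and $T_m$. The word $S$ is tame and has peaks only at $1$. All token positions in members of $\cW$ lie in $H$. So Lemma \ref{step} shows, by induction on the derivation, that all peaks of $U$ are at elements of $H$.

The word $L$ begins and ends with $\ta$ and has no factor $\tb\tb$. Hence the first rule can destroy neither a factor $\tb\tb$ nor a first or last letter different from $\ta$. Since $S\del\eps$, the word $S$ also begins and ends with $\ta$ and has no factor $\tb\tb$. So no left side of a rule can overlap a factor $\tb\tb$.

Thus the displayed factor $\tb\tb$ of $T_m$ survives in $U$. Since the rules preserve the action, the prefix before it still leads to $(\ga_m,N)$. So $U$ has a peak at $\ga_m$, and $\ga_m\in H$. By Lemmata \ref{mon} and \ref{bc} the number $m$ stops.\hfill$\Box$

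\begin{theo}
There is a semi-Thue system with two rules whose accessibility problem and common descendant problem are undecidable, even when the first of the two input words is fixed.
\end{theo}
Proof. Apply Theorem \ref{acc} to the table which Lemma \ref{conway} provides for an undecidable set $E$.\hfill$\Box$

\medskip
Two letters are enough here and in the next section. Replace $\ta,\tb,\tc$ by $010$, $0110$, $01110$. In a coded word the factor $01$ occurs only at the beginning of a coded letter, so the coded rules act on coded words exactly as the original rules do.

\section{Base change and the termination problem for two rules}

In the previous section $M$ contains $S$, and so infinite derivations abound. We now let the tokens $\tp$ and $\tv$ come from different firings. To this end we carry out the base changes on numerals and record the computation in the plane $\langle u,w\rangle$.

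A \emph{sweeping machine} has a finite alphabet $\Sigma$ and a finite set $Q$ of states. The alphabet consists of two end marks $\lend,\rend$ and of inner symbols, among them a blank $\bl$. Each state is either a right state or a left state. A configuration is a word $\lend XqY\rend$, where $q\in Q$ and $X,Y$ consist of inner symbols. A right state scans the symbol to its right, and a left state scans the symbol to its left.

For each pair $\tau=(q,\sigma)$ of a state and a scanned symbol there is at most one instruction. It has one of the following forms, where $\sigma,\sigma'$ are inner symbols. The last two columns are explained below.
\begin{center}
\begin{tabular}{clccll}
&instruction&$q$&$q'$&new state&new symbols\\ \hline
1.&$q\sigma\mapsto\sigma'q'$&right&right&$(1,0)$&$(0,1)$\\
2.&$\sigma q\mapsto q'\sigma'$&left&left&$(-1,0)$&$(0,1)$\\
3.&$q\rend\mapsto q'\bl\rend$&right&left&$(-1,1)$&$(0,2)$, $(1,2)$\\
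4.&$\lend q\mapsto\lend\bl q'$&left&right&$(1,1)$&$(-1,2)$, $(0,2)$
\end{tabular}
\end{center}
We call the instructions of the last two forms \emph{turns}. The machine halts when no instruction applies.

\begin{lem}\label{sweep}
There is a sweeping machine with a right state $q_0$ such that the following holds. If $Y_m$ is the base $k$ numeral of $m$, least significant digit first, then the machine halts from $\lend q_0Y_m\rend$ iff $m$ stops.
\end{lem}
Proof. The machine keeps a numeral between blanks. It tests in one sweep whether the value is $1$, and in this case it halts. Otherwise it performs a base change in its next sweep to the right. It replaces the first digit $l$ by a blank, so that the remaining digits denote $b$. It multiplies these by $k_l$ and adds $e_l$ in the usual way, keeping $l$ and the carry in its state. The carry never exceeds $\max\{k_l,e_l\}$.

The final carry is written, with at least one digit, on the blanks to the right. If there are too few of them, the machine first makes idle sweeps, whose turns supply new blanks. Then it returns to the test.\hfill$\Box$

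\medskip
Fix this machine. We now take $n:=|Q\times\Sigma|$ and index the letters $s_\tau$ by the pairs $\tau\in Q\times\Sigma$. The lemmata on codes and traces hold for every $n$ and every $\cW$.

\begin{defi}
\begin{enumerate}
\item For $q\in Q$ and $\sigma\in\Sigma$ define the \emph{bundles}
\begin{align*}
q^\circ&:=\prod_{\sigma\in\Sigma}s_{(q,\sigma)}\,\tp\,s_{(q,\sigma)}^{-1}\ \mbox{ ($q$ right)},&
\sigma^+&:=\prod_{q\ \mathrm{right}}s_{(q,\sigma)}\,\tv\,s_{(q,\sigma)}^{-1},\\
q^\circ&:=\prod_{\sigma\in\Sigma}s_{(q,\sigma)}\,\tv\,s_{(q,\sigma)}^{-1}\ \mbox{ ($q$ left)},&
\sigma^-&:=\prod_{q\ \mathrm{left}}s_{(q,\sigma)}\,\tp\,s_{(q,\sigma)}^{-1}.
\end{align*}
\item A word over $\Sigma\cup Q$ with exactly one state is \emph{translated} as follows. A symbol $\sigma$ to the left of the state becomes $u\,\sigma^-$, and a symbol $\sigma$ to its right becomes $\sigma^+u$. A right state $q$ becomes $uw^{-1}q^\circ$, and a left state $q$ becomes $q^\circ wu$.
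\item A \emph{picture} of a configuration is its translation, preceded and followed by words in $u^{\pm1},w^{\pm1}$. The \emph{place} of a state or symbol in a picture is the value $u^iw^j$ of the prefix before its bundle. We also write it as $(i,j)$ and speak of column $i$ and row $j$.
\end{enumerate}
\end{defi}

The state and the scanned symbol have the same place. The tokens of a bundle with place $e$ have positions of the form $es_\tau$. For $\tau=(q,\sigma)$ the letter $s_\tau$ occurs in just two bundles, one for $q$ and one for $\sigma$, and these carry different tokens.

Consider an instruction with pair $\tau=(q,\sigma)$. Its left side translates into
$$X\,q^\circ\sigma^+\,Y\ \mbox{ with }X=uw^{-1},\ Y=u,\qquad\mbox{or}\qquad X\,\sigma^-q^\circ\,Y\ \mbox{ with }X=u,\ Y=wu,$$
according to whether $q$ is a right or a left state. Let $B_\tau$ be the translation of its right side, followed by $u^{-1}w^{-2}$ for the third form and preceded by $u^{-1}w^2$ for the fourth form. Then $XY$ and $B_\tau$ have the same value, namely $u^2w^{-1}$ for a right state and $u^2w$ for a left state. So
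$$W_\tau:=s_\tau^{-1}X^{-1}B_\tau Y^{-1}s_\tau$$
is null. From now on $\cW$ is the set of these words $W_\tau$.

The last two columns of the list of instructions give the places of the bundles in $X^{-1}B_\tau$. These are the places of the new state and the new symbols relative to the old state. In each line they are distinct and different from $(0,0)$.

\begin{lem}\label{pict}
Let $Z$ be a picture of a configuration to which the instruction with pair $\tau$ applies. Replacing the translation of its left side by $B_\tau$ gives a picture $Z'$ of the next configuration. We have $Z\Rightarrow Z'$, with one replacement of $\tp\tv$.
\end{lem}
Proof. The extra letters in $B_\tau$ occur only next to an end mark, so $Z'$ is a picture. Deleting moves reduce the two adjacent bundles to $s_\tau\,\tp\tv\,s_\tau^{-1}$. We replace $\tp\tv$ by $W_\tau$, and $Xs_\tau W_\tau s_\tau^{-1}Y$ cancels to $B_\tau$.\hfill$\Box$

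\medskip
Given $m$, let $Z_0$ be the translation of $\lend q_0Y_m\rend$, and let $Z_0,Z_1,\ldots$ be the pictures of the run which are provided by Lemma \ref{pict}. Put $U_m:=\cd{Z_0}$. Let $\pi_j$ be the place of the state in $Z_j$, and let $\tau_j$ be the pair of the state and the scanned symbol in $Z_j$. Symbols which are not rewritten keep their places.

\begin{lem}\label{place}
\begin{enumerate}
\item The places $\pi_j$ are pairwise distinct.
\item No place carries two different symbols during the run.
\end{enumerate}
\end{lem}
Proof. During a sweep the state moves strictly monotonically along one row, and every turn raises the row by one. This proves the first assertion.

The row of the first sweep contains only symbols of $Z_0$. If a sweep runs in row $j$, then row $j+1$ receives symbols from two sources. The steps of the first two forms in this sweep write one symbol in each column they visit. The preceding turn writes two symbols in the two columns behind the starting column of the sweep. For the first sweep the second source is instead the left end mark of $Z_0$, which also lies behind the starting column. So all these places are distinct.\hfill$\Box$

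\begin{theo}\label{term}
All derivations from $U_m$ in $\cR(\cW)$ are finite iff $m$ stops.
\end{theo}
Proof. If $m$ does not stop, then Lemmata \ref{sweep}, \ref{pict} and \ref{sim} give an infinite derivation.

Assume that $m$ stops. Then the run has finitely many pictures $Z_0,\ldots,Z_h$. Put $\de_j:=\pi_js_{\tau_j}$. We identify a peak at $\de$ with a token $\tp$ at position $\de$, and a valley at $\de$ with a token $\tv$ at position $\de$.

Call a token \emph{genuine} if it occurs at the same position in some $Z_j$. Call it \emph{stray} if its position is
\begin{equation}\label{stray}
\pi_j\,s_{\tau_j}\,s_\tau^{-1}\,e\,s_{\tau'}\qquad\mbox{with }\tau\neq\tau_j,
\end{equation}
where $W_\tau$ has this token at position $s_\tau^{-1}es_{\tau'}$ and $e\in\langle u,w\rangle$.

We claim that, in every derivation from $U_m$, all peaks and valleys are genuine or stray, and that the second rule fires only at the elements $\de_j$. We use induction on the derivation. By Lemma \ref{trace} the word $U_m$ is tame and has only genuine tokens. By Lemma \ref{step} we need only consider a firing at some $\de$, and then both $\tp$ and $\tv$ are present at $\de$.

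Case 1. One of these two tokens is stray. Since $e\neq1$ and $\tau\neq\tau_j$, the expression (\ref{stray}) is reduced in the free product $\Gamma$. Genuine positions contain only one free letter, so the other token is stray as well. Moreover $\de$ determines $\tau$ and $e$. Hence both tokens come from the same bundle of $W_\tau$. This is impossible, since a bundle contains only one kind of token.

Case 2. Both tokens are genuine. Then $\de=\pi s_{(q,\sigma)}$ for a place $\pi$. One token belongs to the state $q$ and the other to the symbol $\sigma$, both with place $\pi$. So $\pi=\pi_j$ for some $j$, and Lemma \ref{place} gives $(q,\sigma)=\tau_j$. Thus $\de=\de_j$. The new tokens which come from $W_{\tau_j}$, if this word exists, occur in $Z_{j+1}$. Those which come from any other $W_\tau$ are stray. This proves the claim.

Let $c_j$ count the entries of the trace which are peaks at $\de_j$, if the state of $Z_j$ is a right state, and valleys at $\de_j$ otherwise. By Lemma \ref{step} the first rule does not increase $c_j$. A firing at $\de_i$ can increase $c_j$ only through the bundle of the new state, whose place is $\pi_{i+1}$. By Lemma \ref{place} this requires $j=i+1$. Every firing at $\de_j$ decreases $c_j$.

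Induction on $j$ now shows that a derivation fires only finitely often at each $\de_j$. So it uses the second rule finitely often. Since the first rule shortens words, the derivation is finite.\hfill$\Box$

\begin{theo}
\begin{enumerate}
\item There is a semi-Thue system with two rules whose termination problem is undecidable.
\item There are a semi-Thue system with two rules and a primitive recursive sequence of words $V_i$ such that the statement ``for every $i$ the lengths of the derivations from $V_i$ are bounded'' is true but unprovable in $\mathrm{ID}_1$.
\end{enumerate}
\end{theo}
Proof. The first assertion follows from Lemma \ref{conway} and Theorem \ref{term}.

For the second assertion let $E$ be the set of starting values whose Goodstein sequence reaches $0$, where we use the extended Ackermann function and base change in both arguments. By \cite[Theorems 3 and 4]{W} every number belongs to $E$, but $\mathrm{ID}_1$ does not prove this. Apply Lemma \ref{conway} to a register machine which computes these sequences, and put $V_i:=U_{c\cdot2^i}$. The statement is true by Theorem \ref{term} and K\"onig's lemma.

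The simulations in Lemmata \ref{conway}, \ref{sweep}, \ref{pict} and \ref{sim} are primitive recursive. So $\mathrm{PRA}$ proves that $V_i$ has a derivation of length at least $j$ whenever the register machine runs for $j$ steps on input $i$. Hence, provably in $\mathrm{PRA}$, the statement implies that every number belongs to $E$.\hfill$\Box$

\medskip
Of the four problems studied in \cite{MS}, uniform termination is not settled by our argument. It asks whether a given system terminates on all words, whereas Lemma \ref{step} controls only tame words and Theorem \ref{term} only the words $U_m$. Nor do we obtain anything about the word problem for semigroups with two relations. Indeed $S\del\eps$ and $M\del\eps$, so our second rule becomes redundant once the first may be used in both directions.

\end{document}
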